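# The fundamental group of the complement of a generic branch curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the fundamental group of the affine complement of the branch curve of a general projection $X\to\mathbb P^2$, for every smooth projective surface $X$ and every 5-very ample linear system. The answer is an explicit generalization of the Moishezon–Teicher group $\tilde B_n$. It depends only on the degree and on the fundamental group of a torus bundle over $X$ with one marked fibre class. This proves both conjectures of Auroux–Donaldson–Katzarkov–Yotov, including the one for symplectic 4-manifolds. For 5-very ample systems it also proves Teicher's virtual solvability conjecture for all simply connected surfaces, and answers Liedtke's question on Galois closures.

## 1. Introduction

### 1.1. The problem

Let $X$ be a smooth connected complex projective surface, $K$ its canonical bundle and $L$ a very ample line bundle. Three general sections of $L$ define a covering $f:X\to\mathbb P^2$ of degree $n=L^2$, with ramification curve $R$ and branch curve $B$. Put
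$$G=\pi_1(\mathbb C^2\setminus B),\qquad \bar G=\pi_1(\mathbb P^2\setminus B)=G/\langle\delta\rangle .$$
Here the line at infinity $\ell_\infty$ is general, and $\delta$ is a large circle in a general affine line. It is central in $G$.

The meridians of $B$ (the "geometric generators") form a conjugacy class that generates $G$. The monodromy $\theta:G\to S_n$ sends them to transpositions, and $\deg:G\to\mathbb Z$ sends them to $1$. Call two meridians *disjoint* if their transpositions are disjoint, and *adjacent* if their transpositions share exactly one index. The *stabilized group* $G^{\rm st}$ of [ADKY] is the quotient of $G$ by the commutators of disjoint meridians.

Moishezon and Teicher proposed $G$ as an invariant for separating components of moduli spaces of surfaces. Their computations led to the quotient $\tilde B_n$ of the braid group by commutators of transversal half-twists, studied in [Te1].

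The group $G$ has been computed for special families:

- smooth surfaces in $\mathbb P^3$, where $G=B_n$ [Mo];
- complete intersections of higher codimension, where $G=\tilde B_n$ [Ro];
- $\mathbb P^2$, $\mathbb P^1\times\mathbb P^1$, $\mathbb F_1$ and several other surfaces (see [MT], [ADKY, §4], [FT]).

Friedman and Teicher [FT] proved virtual solvability for surfaces with a degeneration to planes that satisfies several combinatorial conditions. For arbitrary surfaces, only quotients were known. The paper [ADKY] constructs an abelian quotient of $\ker(\theta,\deg)$ when $X$ is simply connected. Liedtke [Li] computes a quotient of the fundamental group of the Galois closure $X_{\rm gal}$ of $f$.

To our knowledge, the following problems have remained open.

1. **Teicher** [Te2, Te3] asked for which simply connected surfaces $\bar G$ is an extension of a symmetric group by a solvable group. She conjectured virtual solvability for large classes of surfaces.
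2. **[ADKY, Conjecture 1.3].** $G=G^{\rm st}$ for high powers of an ample bundle.
3. **[ADKY, Conjecture 1.6].** For simply connected symplectic 4-manifolds in high degree, the abelian quotient above is the abelianization of $\ker(\theta,\deg)\subset G^{\rm st}$. The commutator subgroup of this kernel is a quotient of $(\mathbb Z/2)^2$.
4. **[Li, Question 3.4].** For sufficiently ample $L$, do disjoint meridians commute, and do adjacent meridians satisfy the braid relation?

### 1.2. Results

Groups act on the right. We write $g^h=h^{-1}gh$, $[g,h]=g^{-1}g^h$ and $[n]=\{1,\dots,n\}$.

**Definition.** Let $H$ be a group, $\kappa\in H$ a central element, and $n\ge4$. The group $\tilde B_n(H,\kappa)$ has generators $x_{ij}(a)$, for $i\ne j$ in $[n]$ and $a\in H$. Its relations are the following, for distinct $i,j,k,l$:
$$x_{ij}(a)=x_{ji}(\kappa a^{-1}),\tag{R1}$$
$$[x_{ij}(a),x_{kl}(b)]=1,\tag{R2}$$
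$$x_{ij}(a)^{x_{jk}(b)}=x_{ik}(ab).\tag{R3}$$

We will see that $\tilde B_n(\mathbb Z,1)=\tilde B_n$. Regard $H\wr S_n$ as the group of monomial matrices over $H$. There is a homomorphism
$$\rho:\tilde B_n(H,\kappa)\to H\wr S_n$$
sending $x_{ij}(a)$ to the matrix with $(i,j)$ entry $a$, $(j,i)$ entry $\kappa a^{-1}$, and $(k,k)$ entry $1$ for $k\neq i,j$.

Let $\Pi$ be the fundamental group of the $(\mathbb C^*)^2$-bundle $L^\times\times_X(K\otimes L^3)^\times$, where the superscript $\times$ means that the zero section is removed. Let $\lambda,\kappa\in\Pi$ be the classes of the two fibre circles, in this order. They are central, and there is an exact sequence
$$\pi_2(X)\xrightarrow{\ \alpha\mapsto(\alpha\cdot L,\ \alpha\cdot(K+3L))\ }\mathbb Z\lambda\oplus\mathbb Z\kappa\to\Pi\to\pi_1(X)\to1. \tag{1}$$

A subspace $V\subset H^0(X,L)$ is *5-very ample* if $V\to H^0(L|_Z)$ is onto for every subscheme $Z$ of length at most $6$. For example, the complete linear system of a tensor product of at least five very ample bundles is 5-very ample [BS].

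**Theorem A.** *Let $X$ be any smooth connected projective surface, and let $f$ be given by three general sections of a 5-very ample system. Then disjoint meridians commute in $G$, adjacent meridians satisfy the braid relation, and*
$$\pi_1(\mathbb C^2\setminus B)\cong\tilde B_n(\Pi,\kappa).$$
*The meridians correspond to the elements $x_{ij}(a)$. The kernel of $\rho:G\to\Pi\wr S_n$ is central.*

**Theorem B.** *Let $(X,\omega)$ be a closed connected symplectic 4-manifold with $[\omega]/2\pi$ integral. Let $f=f_k$ be the Auroux–Katzarkov covering [AK], and let $L$ be the $k$-th power of the prequantum bundle. For large $k$ we have $G^{\rm st}\cong\tilde B_n(\Pi,\kappa)$.*

If $X$ is simply connected, then $\Pi=\mathbb Z^2/\Lambda$, where $\Lambda$ is the image of the first map in (1). Let $\mathcal R_n\subset\mathbb Z^n$ be the lattice of vectors with sum zero.

**Theorem C.** *Suppose $X$ is simply connected. Let $\mathcal G$ be the group $G$ of Theorem A or the group $G^{\rm st}$ of Theorem B, and let $\mathcal G^0=\ker(\theta,\deg)$. Then*
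$$\mathcal G^0/[\mathcal G^0,\mathcal G^0]\cong(\mathbb Z^2/\Lambda)\otimes\mathcal R_n,\qquad[\mathcal G^0,\mathcal G^0]\cong(\mathbb Z/2)^r,$$
*where $r\in\{0,1,2\}$ counts how many of the two classes $K$, $K+L$ are divisible by $2$ in $H^2(X,\mathbb Z)$. The group $\ker\theta$ is nilpotent of class at most $2$, and $\mathcal G$ is virtually abelian.*

The formula for $r$ agrees with the computations for $\mathbb P^1\times\mathbb P^1$, $\mathbb P^2$ and $\mathbb F_1$ recorded in [ADKY, Theorems 4.1, 4.2, 4.5].

**Corollary D.** *In the situation of Theorem A:*

1. *Each of $G$ and $\bar G$ is virtually solvable if and only if $\pi_1(X)$ is. The same holds for virtual nilpotence.*
2. *The group $G$ depends only on the oriented homotopy type of $X$ together with the classes $c_1(K)$ and $c_1(L)$.*
3. *If $X$ is simply connected and $c_1(L)$ has divisibility $m$, then $\pi_1(X_{\rm gal})\cong(\mathbb Z/m)^{n-2}$.*

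For arbitrary $X$, Theorem A says that Liedtke's subgroup $C^{\rm aff}$ is trivial. So when $L$ is a product of five very ample bundles, the quotient of $\pi_1(X_{\rm gal})$ described in [Li] is the whole group.

Some positivity is necessary in Theorem A, as surfaces in $\mathbb P^3$ show. We do not claim that the constant $5$ is optimal.

### 1.3. Method

We never degenerate $X$ or compute a braid monodromy factorization. Sections 2 and 3 compute $G^{\rm st}$ from the Lefschetz theorem for $R$ and a coordinatization argument. Section 4 proves that $G=G^{\rm st}$. There we vary the projection and reduce all the required commutation relations to one local relation among four colliding points. That relation is the defining relation of $\tilde B_4$. It holds because four points on a surface can collide to the scheme $x^2=y^2=0$.

Several ingredients have antecedents. The coordinatization resembles that of Dowling geometries [KK]. Analogues of $\tilde B_n(H,1)$ with involutive generators occur in [RTV] and [Li]. Our use of tubular neighbourhoods and generic fibrations follows Nori [No], and Proposition 4.2 is in the spirit of Shimada [Sh].

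We use two standard facts about a connected complex manifold. Removing a proper closed analytic subset induces a surjection on $\pi_1$, whose kernel is normally generated by meridians of the codimension-one components. The meridians of an irreducible hypersurface are all conjugate.

## 2. Groups generated by lifts of transpositions

In this section $n\ge4$, and $G$ is any group generated by a conjugacy class $\mathcal M$, whose elements we call meridians. We are given a surjection $\theta:G\to S_n$ sending meridians to transpositions.

Let $\mathcal M_{ij}$ be the set of meridians over $(i\,j)$. For $J\subset[n]$, let $G[J]$ be the subgroup generated by the $\mathcal M_{jk}$ with $j,k\in J$. Put $N_i=G[[n]\setminus\{i\}]$. It is a normal subgroup of the stabilizer $G_i$ of $i$. We consider four conditions.

- **(C)** Disjoint meridians commute.
- **(B)** Adjacent meridians satisfy $\sigma\tau\sigma=\tau\sigma\tau$.
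- **(T)** For one, hence every, $i$, the group $N_i$ acts transitively by conjugation on the meridians that move $i$.
- **(W)** $G$ has a presentation whose generators are meridians and whose relations have the form $x^w=y$, with $x,y$ generators and $w$ a word.

**Lemma 2.1.** *Assume (C) and (T).*

*(a) If $i\notin J$ and $|J|\ge2$, then $G[J]$ is transitive on $\bigcup_{j\in J}\mathcal M_{ij}$.*

*(b) If $|J|\ge3$, all meridians supported in $J$ are conjugate in $G[J]$.*

*(c) If one adjacent pair satisfies the braid relation, then (B) holds.*

*Proof.* (a) We use descending induction on $J$, starting from (T). Suppose the claim holds for $J\cup\{m\}$, where $m\notin J\cup\{i\}$. Two elements of $\bigcup_{j\in J}\mathcal M_{ij}$ are then related by successive conjugations by meridians supported in $J\cup\{m\}$ or their inverses. By (C), we may omit each step whose conjugator is disjoint from the current meridian. Every remaining step changes the index paired with $i$. We remove the visits of this index to $m$.

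Consider steps $j\to m\to k$, which conjugate $\sigma\in\mathcal M_{ij}$ by $\tau\in\mathcal M_{jm}^{\pm1}$ and then by $\upsilon\in\mathcal M_{mk}^{\pm1}$. If $j\neq k$, then $\upsilon$ commutes with $\sigma$, so
$$\sigma^{\tau\upsilon}=\sigma^{\upsilon\tau^\upsilon}=\sigma^{\tau^\upsilon},\qquad \tau^\upsilon\in\mathcal M_{jk}^{\pm1}.$$
If $j=k$, insert $\omega\omega^{-1}$ between the two steps, with $\omega\in\mathcal M_{ml}$ and $l\in J\setminus\{j\}$. Then apply the previous case twice.

(b) By (a), two such meridians are conjugate in $G[J]$ if they share an index. Any two are linked by a chain of such pairs.

(c) Given two ordered adjacent pairs, conjugate them so that they have the same first member $\sigma\in\mathcal M_{12}$. Conjugating by $\sigma$ if necessary, we may assume that both second members move $2$. By (a) they are conjugate under $G[\{3,\dots,n\}]$, which centralizes $\sigma$. So all ordered adjacent pairs are conjugate. ∎

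**Lemma 2.2.** *In $\tilde B_n(H,\kappa)$, the set $\mathcal X$ of generators is a conjugacy class on which $\rho$ is injective. The kernel of $\rho$ is central.*

*Proof.* Write $\mathcal X_{ij}=\mathcal X_{ji}=\{x_{ij}(a):a\in H\}$. Conjugation by $x_{jk}(b)$ fixes the generators disjoint from it. For $i\ne j,k$ it interchanges $\mathcal X_{ij}$ and $\mathcal X_{ik}$. It therefore preserves
$$\mathcal X_{jk}=\{\sigma^\tau:\sigma\in\mathcal X_{ji},\,\tau\in\mathcal X_{ik}\}=\{\sigma^\tau:\sigma\in\mathcal X_{ki},\,\tau\in\mathcal X_{ij}\}.$$
So $\mathcal X$ is invariant under conjugation, and by (R3) it is a single class. Injectivity of $\rho$ on $\mathcal X$ follows from (R1) and the definition of $\rho$. Hence $\ker\rho$ centralizes $\mathcal X$. ∎

**Proposition 2.3.** *Assume (C), (B) and (W). Then the class $\kappa\in G_1/N_1$ of the square of a meridian moving $1$ is central, and $G\cong\tilde B_n(G_1/N_1,\kappa)$. Under this isomorphism $\mathcal M_{ij}$ corresponds to $\mathcal X_{ij}$, and the $(1,1)$ entry of $\rho$ on $G_1$ is the quotient map.*

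*Proof.* For distinct $i,j,k$, define a product
$$\mathcal M_{ij}\times\mathcal M_{jk}\to\mathcal M_{ik},\qquad\sigma*\tau=\sigma^\tau=\tau^{\sigma^{-1}}.$$
The last equality is (B), and it shows that the product is bijective in each variable. By (C), $(\sigma*\tau)*\upsilon=\sigma*(\tau*\upsilon)$ along any chain of four distinct indices. Until Step 4 we treat $\mathcal M_{ij}$ and $\mathcal M_{ji}$ as separate sets.

*Step 1: there are $e_{ij}\in\mathcal M_{ij}$ with $e_{ij}*e_{jk}=e_{ik}$ for all distinct $i,j,k$.* In this step $j,k,l$ are distinct and different from $1$. Choose the $e_{1j}$ arbitrarily, and define $e_{jk}$ by $e_{1j}*e_{jk}=e_{1k}$. Multiplying on the left by $e_{1j}$ and cancelling gives $e_{jk}*e_{kl}=e_{jl}$. Define $e_{j1}$ by $e_{j1}*e_{1k}=e_{jk}$. Multiplying on the right by $e_{kl}$ shows that this is independent of $k$. Finally $e_{jk}*e_{k1}=e_{j1}$, as one sees by multiplying on the right by $e_{1l}$.

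*Step 2: coordinates.* Consider the cell complex whose cells are the products of two disjoint nonempty faces of the simplex on $[n]$. It is the boundary of the convex hull of the roots of type $A_{n-1}$. So it is a sphere $S^{n-2}$, and is simply connected.

Attach $\mathcal M_{ij}$ to the vertex $(i,j)$. Attach to the edges the bijections given by left or right multiplication by the $e$'s. Step 1 and associativity show that these bijections commute around every triangle and square. The triangle identities also show that opposite orientations of an edge give inverse bijections. Hence there are a set $H$ and bijections $x_{ij}:H\to\mathcal M_{ij}$ with
$$x_{ij}(a)*e_{jk}=x_{ik}(a)=e_{ij}*x_{jk}(a).$$

*Step 3: the group law.* Define $ab$ by $x_{ij}(a)*x_{jk}(b)=x_{ik}(ab)$. By associativity of $*$, this operation is unchanged when one of $i,j,k$ is replaced by a fourth index $l$. For the outer indices, multiply by $e_{li}$ or $e_{kl}$. For the middle index, use
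$$(x_{ij}(a)*e_{jl})*x_{lk}(b)=x_{ij}(a)*(e_{jl}*x_{lk}(b)).$$
Such replacements connect all ordered triples, so the operation is independent of the triple. It is associative and bijective in each variable. Thus $H$ is a group, and (R3) holds.

*Step 4: relation (R1).* Define $\iota_{ij}:H\to H$ by the equality $x_{ij}(a)=x_{ji}(\iota_{ij}a)$ in $G$. Apply the braid relation $(\sigma^\tau)^\sigma=\tau$ to $\sigma=x_{ij}(a)$ and $\tau=x_{jk}(1)$. It gives
$$\iota_{ik}(a)\,a=\iota_{jk}(1).$$
Taking $a=1$, we see that $\kappa_k=\iota_{jk}(1)$ is independent of $j$. So $\iota_{ik}(a)=\kappa_ka^{-1}$. Since $\iota_{ki}\iota_{ik}$ is the identity, $\kappa_ia\kappa_k^{-1}=a$ for all $a$. Thus all the $\kappa_i$ equal one central element $\kappa$, and (R1) holds.

*Step 5: the isomorphism.* We now have a surjection $\tilde B_n(H,\kappa)\to G$ that maps $\mathcal X$ bijectively to $\mathcal M$. Lift the generators in (W) to $\mathcal X$. Each relation $x^w=y$ holds for the lifts, because both sides lie in $\mathcal X$ and have the same image. We obtain a homomorphic section. It maps $\mathcal M$ into $\mathcal X$ by Lemma 2.2, hence onto $\mathcal X$. So it is surjective, and $G\cong\tilde B_n(H,\kappa)$.

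*Step 6: identification of $H$.* Regard a coset $N_ig$ as an arrow from $i$ to $i\theta(g)$. These arrows form a groupoid whose vertex group at $1$ is $G_1/N_1$. Taking the entry in row $i$ of $\rho(g)$ defines a functor to $H$.

Call $[i,a,j]=N_ix_{ij}(a)$ an edge. Since $x_{jk}(b)\in N_i$, relation (R3) gives
$$[i,a,j]\,[j,b,k]=[i,ab,k]\qquad(i,j,k\text{ distinct}).$$
Hence $[i,a,j][j,a^{-1},i][i,1,k]=[i,1,k]$. So the inverse of an edge is an edge, and every arrow is a product of edges.

Any product of three edges can be shortened. This is immediate unless it has the form $i\to j\to i\to j$. In that case, subdivide the last edge through a third index and then contract three times. It follows that every arrow from $1$ to $2$ is an edge. The functor is thus bijective on these arrows, and hence on the vertex group. It sends $x_{1j}(a)^2$ to $\kappa$. ∎

**Example 2.4.** The group $\tilde B_n$ satisfies (W). It satisfies (C) and (B) by [ADKY, Lemmas 3.3, 3.4]. In terms of the Artin generators, the stabilizer of $1$ is generated by $X_1^2,X_2,\dots,X_{n-1}$, so $G_1/N_1$ is generated by $\kappa$. The total winding number of the first strand around the others shows that $\kappa$ has infinite order. Hence $\tilde B_n=\tilde B_n(\mathbb Z,1)$.

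## 3. The stabilized group

Let $f$ be as in Theorem A or Theorem B. In Theorem A we have $n\ge5$, since $L$ has at least six independent sections on a general curve of the system. We use the following four facts.

**(F1)** The curve $R$ is the transverse zero set of the Jacobian $j$, a section of $K\otimes L^3$. Along $R$, the map $f$ has the fold and cusp local models. The map $R\to B$ is generically injective, and $B$ has only cusps and transverse double points. See [CF, Theorem 1.1], [AK] and [Au2, §3.1].

**(F2)** The group $G$ has a presentation as in (W), and $\delta$ is central. This follows from the Zariski–van Kampen theorem; see [ADKY, §2] for both settings.

**(F3)** The manifold $X$ is obtained from a tubular neighbourhood $\nu R$ by attaching handles of index at least $2$. In particular $R$ is connected, and $\pi_1(\partial\nu R)\to\pi_1(X\setminus R)$ is onto.

This is the Morse-theoretic form of the Lefschetz theorem, applied to $\log|j|^2$. In the algebraic case it applies because $K+3L$ is ample (see [CF, §3]). In the symplectic case, $j$ is asymptotically holomorphic and uniformly transverse to zero [Au2, Definition 3.2(3), Theorem 3.1], so the argument of [Do] and [Au1] applies. Indeed, at a critical point of $\log|j|^2$ one has $|\partial j|=|\bar\partial j|=O(k^{-1/2})$ in the rescaled metric. Transversality then bounds $|j|$ from below. So the Levi form of $\log|j|^2$ is negative definite there for large $k$, and the index is at least $2$.

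**(F4)** The curve $B$ has a cusp.

In the algebraic case, $\bar G$ would otherwise be abelian by the Deligne–Fulton theorem [De]. In the symplectic case, counting points in fibres gives $e(X)=3n-e(R)-\#\text{cusps}$. So there are $12L^2+9K\cdot L+2K^2-e(X)$ cusps, and this number is positive for large $k$.

Since $R$ is connected, the meridians form one conjugacy class. Since $X$ is connected, $\theta$ is onto. So $G$ is a group of the kind considered in Section 2.

**Lemma 3.1.** *The group $G$ satisfies (T). There is an isomorphism $G_1/N_1\cong\Pi$ sending $\delta^{-1}$ to $\lambda$, and the square of a meridian moving $1$ to $\kappa$.*

*Proof.* Put $C_\infty=f^{-1}(\ell_\infty)$. Covering theory gives $G_1=\pi_1(X\setminus f^{-1}(B\cup\ell_\infty))$. The meridians of $B$ that fix $1$ are exactly those that lift to meridians of $f^{-1}(B)\setminus R$. Therefore
$$G_1/N_1=\pi_1(X\setminus(R\cup C_\infty)).$$
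Every meridian of $C_\infty$ is conjugate in $G$ to $\delta^{-1}$, hence equal to it.

Let $\sigma$ be a meridian moving $1$, and let $B^\circ$ be the smooth part of $B\cap\mathbb C^2$. Using the path that defines $\sigma$, place the base point in a punctured tubular neighbourhood of $B^\circ$. This neighbourhood is homotopy equivalent to an oriented circle bundle with fibre $\sigma$, so its fundamental group centralizes $\sigma$.

It is doubly covered by a punctured tubular neighbourhood of $R$ minus a finite set. By (F3), the fundamental group of this double cover maps onto $\pi_1(X\setminus R)=G_1/N_1\langle\delta\rangle$. Since $\delta$ also centralizes $\sigma$, we get
$$G_1=C_{G_1}(\sigma)\,N_1.\tag{2}$$

If $\sigma^g$ moves $1$, then $g$ or $\sigma g$ lies in $G_1$. So $G_1$ is transitive on the meridians moving $1$, and (2) gives (T). Equation (2) also shows that $\sigma^2$, a meridian of $R$, is central in $G_1/N_1$.

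Thus the kernel of $G_1/N_1\to\pi_1(X)$ is generated by the central elements $\delta^{-1}$ and $\sigma^2$. A sphere of class $\alpha$ transverse to $C_\infty\cup R$ gives the relation
$$(\delta^{-1})^{\alpha\cdot L}(\sigma^2)^{\alpha\cdot(K+3L)}=1.$$
The equations of $C_\infty$ and $R$ define a section of the torus bundle over $X\setminus(R\cup C_\infty)$. It induces a homomorphism $G_1/N_1\to\Pi$ over $\pi_1(X)$, with $\delta^{-1}\mapsto\lambda$ and $\sigma^2\mapsto\kappa$. By (1) and the relations just found, this is an isomorphism. ∎

**Theorem 3.2.** *In both settings, $G^{\rm st}$ satisfies (B) and is isomorphic to $\tilde B_n(\Pi,\kappa)$.*

*Proof.* Of two disjoint meridians, at least one fixes $1$, and so does its conjugate by the other. Their commutator therefore lies in $N_1$. So stabilization does not change $G_1/N_1$.

The group $G^{\rm st}$ satisfies (C) and (T). It satisfies (W), because the added relations can be written in the required form. A cusp supplies an adjacent pair satisfying the braid relation, so (B) holds by Lemma 2.1(c). Now apply Proposition 2.3 and Lemma 3.1. ∎

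This proves Theorem B.

## 4. Disjoint meridians commute

Throughout this section $V$ is 5-very ample. For a finite subscheme $Z$, let $V(-Z)$ be the space of sections vanishing on $Z$. If $Z$ has length at most $6$, the codimension of $V(-Z)$ equals that length. If $Z$ has length at most $5$, then $V(-Z)$ generates $I_Z\otimes L$, because every subideal of colength one imposes a further condition.

Let $\mathcal N\subset V^3$ be the open set of triples $s=(s_0,s_1,s_2)$ with no common zero. Each $s\in\mathcal N$ defines a finite map $f_s:X\to\mathbb P^2$. Its branch divisor $B_s$, the pushforward of the ramification divisor, has constant degree $d$ and varies continuously with $s$.

We use affine coordinates $(s_1/s_0,s_2/s_0)$. The fibre over the origin is the length $n$ scheme $Z_s=\{s_1=s_2=0\}$. Put
$$\mathcal U=\{s\in\mathcal N:Z_s\text{ is reduced}\},\qquad\mathcal D=\mathcal N\setminus\mathcal U.$$
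For $p\in\mathbb C^2$, write $s-p=(s_0,\,s_1-p_1s_0,\,s_2-p_2s_0)$. For general $s$, the map $p\mapsto s-p$ induces a homomorphism
$$\iota:G=\pi_1(\mathbb C^2\setminus B_s,0)\to\pi_1(\mathcal U,s).$$
It is compatible with the monodromy actions on $Z_s$.

### 4.1. The kernel of $\iota$ is central

**Lemma 4.1.** *The set of $s\in\mathcal N$ for which $B_s+\ell_\infty$ is not reduced has codimension at least $2$.*

*Proof.* The group $GL_3$ acts freely on $\mathcal N$. A curve contains only finitely many lines, so the condition $\ell_\infty\subset B_s$ has codimension at least $2$ in each orbit. It remains to treat the invariant set $\mathcal B$ where $B_s$ is not reduced.

Call $s\in\mathcal B$ *adapted* if the origin is a general point of a multiple component of $B_s$, with tangent line the first coordinate axis. Near each preimage of such a point, $f_s$ has the form $(\xi,y)\mapsto(\xi,y^e)$, and $\sum(e-1)\ge2$. So an adapted triple satisfies one of two conditions.

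* *Some $e$ is at least $3$.* Then there is a point $x$ with $s_0(x)\neq0$, $s_1(x)=0$, $ds_1(x)\ne0$ and $s_2/s_0\in\mathbb C\,(s_1/s_0)^2+\mathfrak m_x^3$. This has codimension at least $1+5-2=4$.
* *Two of the $e$ equal $2$.* Then there are $x\ne x'$ at which $s_1$ vanishes and $s_2$ vanishes to order at least two. This has codimension at least $2+6-4=4$.

Both counts use only subschemes of length at most $6$.

A plane curve has a one-parameter family of tangent flags, and the flag variety has dimension $3$. So in each orbit contained in $\mathcal B$, the adapted triples have codimension at most $2$. Hence $\operatorname{codim}\mathcal B+2\ge4$. ∎

**Proposition 4.2.** *For general $s$, the kernel of $\iota$ is central in $G$.*

*Proof.* Let $\mathcal N^\circ$ be the largest Zariski open set over which the spaces $\mathbb C^2\setminus B_s$ form a topological fibre bundle. It is nonempty [Ve, Corollaire 5.1] and invariant under the translations $s\mapsto s-p$.

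Over $\mathcal U^\circ=\mathcal U\cap\mathcal N^\circ$, the origin is a section of this bundle. So $\pi_1(\mathcal U^\circ,s)$ acts on $G$. For a loop $\gamma$ in $\mathbb C^2\setminus B_s$, the loop $s-\gamma$ acts by moving the base point along $\gamma$, that is, by conjugation. It therefore suffices to show that the action factors through $\pi_1(\mathcal U)$.

Let $s^*$ be a general point of a divisorial component of $\mathcal U\setminus\mathcal U^\circ$. By Lemma 4.1, a general line $\ell$ through the origin meets $B_{s^*}+\ell_\infty$ in $d+1$ distinct points. Choose based loops generating $\pi_1(\ell\setminus(B_{s^*}\cup\ell_\infty))$.

For $s'$ near $s^*$, the line $\ell$ is still transverse to $B_{s'}+\ell_\infty$, and the same loops generate $\pi_1(\ell\setminus(B_{s'}\cup\ell_\infty))$. By Zariski's theorem on transverse lines, they generate $\pi_1(\mathbb C^2\setminus B_{s'})$. These loops do not depend on $s'$, so a small meridian at $s^*$ acts trivially. Such meridians normally generate the kernel of $\pi_1(\mathcal U^\circ)\to\pi_1(\mathcal U)$. ∎

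### 4.2. Four colliding points

Call an open set $O\subset\mathcal N$ *good* if it has the following property. Any two meridians of $\mathcal D\cap O$ in $O$, with a common base point and with disjoint transpositions as monodromies, commute in $\pi_1(\mathcal U)$.

Let $S\subset\mathcal N$ be the set of $s$ for which $Z_s$ consists of $n-4$ reduced points and one point isomorphic to $\operatorname{Spec}\mathbb C[z]/(z^4)$.

**Lemma 4.3.** *Every point of $S$ has a good neighbourhood.*

*Proof.* Suppose $Z_s$ consists of $n-4$ reduced points and a scheme $Z$ of length $4$ supported at one point. Since $V^2\to H^0(L|_Z)^2$ is onto, the family $(Z_{s'})$ induces a versal deformation of the complete intersection $Z$. So near $s$, the pair $(\mathcal N,\mathcal D)$ is the product of a ball with the pair (base, discriminant) of the miniversal deformation of $Z$ [Lo, Chapter 6]. We use this for two schemes $Z$.

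*The scheme $x^2=y^2=0$.* This scheme occurs. Indeed $V(-Z)$ generates $I_Z\otimes L$, so by Bertini two general members cut out $Z$ and otherwise reduced points. The miniversal deformation is
$$x^2=a+by,\qquad y^2=a'+b'x.$$
Let $D\subset\mathbb C^4$ be its discriminant. The equations are homogeneous for positive weights, so the local fundamental group is $\pi_1(\mathbb C^4\setminus D)$.

Where $b\ne0$, eliminating $y$ gives the quartic
$$(x^2-a)^2-b^2(a'+b'x).$$
This identifies $\{b\neq0\}$ with the product of $\mathbb C^*$ and the space of monic quartics with no cubic term. We obtain a surjection
$$\mathbb Z\times B_4\to\pi_1(\mathbb C^4\setminus D).$$

The point $(a,b,a',b')=(1,0,1,0)$ is not in $D$. So the loop on which $b$ runs around a small circle, with $(a,a',b')=(1,1,0)$, is null-homotopic. The roots along this loop are $\pm\sqrt{1\pm b}$, so its class in $\mathbb Z\times B_4$ is $(1,X_1^2X_3^2)$. It follows that $B_4$ maps onto $\pi_1(\mathbb C^4\setminus D)$, and that the image of $X_1^2X_3^2$ is central.

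The group $\tilde B_4$ is the quotient of $B_4$ by the relation that $X_2$ commutes with $X_1^2X_3^2$ [Te1, Claim 1.0(iv), Lemma 1.2]. So our surjection factors through $\tilde B_4$. The hypersurface $D$ is irreducible, and its meridians are images of half-twists. In $\tilde B_4$, half-twists with disjoint endpoints commute [ADKY, Lemma 3.3]. Hence $s$ has a good neighbourhood. This neighbourhood meets $S$: take $a=a'=b'=0$ and $b\ne0$.

*The scheme $z^4=0$.* A point of $S$ has a neighbourhood $O=W\times W'$. Here $W$ is a polydisc in the space of quartics $z^4+a_2z^2+a_3z+a_4$, $W'$ is a ball, and $S\cap O=\{0\}\times W'$. Weighted scaling of $W$ and contraction of $W'$ shrink $O$ into any neighbourhood of any point of $S\cap O$. This isotopy preserves $\mathcal D$, its complement and its meridians. So if one point of $S\cap O$ has a good neighbourhood, then $O$ is good.

The points of $S$ with a good neighbourhood thus form a nonempty, open and closed subset of $S$. It remains to see that $S$ is connected. The curvilinear subschemes $Z\subset X$ of length $4$ supported at one point form an irreducible variety. The pairs $(Z,s)$ with $s_1,s_2\in V(-Z)$ form a vector bundle over it. The set $S$ is the image of the Zariski open subset where $s\in\mathcal N$ and $Z_s$ has $n-3$ points. ∎

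### 4.3. Commutation in $\pi_1(\mathcal U)$

Fix general $s_0,s_1$. Let $C=\{s_1=0\}$, a smooth connected curve of genus $g$. Let $D_\infty\subset C$ be the set of $n$ zeros of $s_0$, and put $C'=C\setminus D_\infty$. Divisors in this subsection are divisors on $C$. Put
$$M=\{v\in V:(s_0,s_1,v)\in\mathcal U\}.$$
We regard $M$ as a subspace of $\mathcal U$. It is the complement in $V$ of the hyperplanes $V(-p)$, $p\in D_\infty$, and of the irreducible hypersurface $\Delta=\bigcup_{x\in C}V(-2x)$.

Let $T$ be the smooth irreducible variety of tuples $q=(x_1,x_2,v,u)$ with
$$x_1\ne x_2\in C',\qquad v\in M\cap V(-x_1-x_2),\qquad u\in V(-2x_1-2x_2).$$
For $q\in T$, put $\Lambda_q=\{t\in\mathbb C:v+tu\in M\}$. This is a finitely punctured line containing $0$.

For general $q$, the sections $u,v$ have no common zero on $C$ other than $x_1,x_2$. Then $\phi=-v/u:C\to\mathbb P^1$ has degree $n-2$ and has poles at $x_1,x_2$. The divisor of $v+tu$ is $x_1+x_2+\phi^{-1}(t)$. So the punctures of $\Lambda_q$ are the finite critical values of $\phi$ and its finite values on $D_\infty$. We call these the *special values* of $\phi$. By Riemann–Hurwitz there are at most
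$$m=2g-2+2(n-2)+n$$
of them. The number of punctures is lower semicontinuous, so it is at most $m$ for every $q$.

Let $T^\circ$ be the Zariski open set where $u,v$ have no further common zero and there are exactly $m$ punctures. We will see below that it is nonempty.

**Lemma 4.4.** *For $q\in T^\circ$, the image of $\pi_1(\Lambda_q,0)\to\pi_1(M,v)$ contains every meridian of $\Delta$ whose monodromy fixes $x_1$ and $x_2$.*

*Proof.* Let $E$ be the vector bundle of triples $(x_1,x_2,v)$ with $x_1\neq x_2\in C'$ and $v\in V(-x_1-x_2)$. Its open subset $M_2=\{v\in M\}$ is a covering space of $M$.

Let $\Delta'\subset E$ be the closure of the locus where $v$ has a double zero at a third point. It is an irreducible hypersurface, since the spaces $V(-x_1-x_2-2x_3)$ have constant codimension $4$. The meridians in the statement lift to meridians of $\Delta'$, and these are all conjugate in $\pi_1(M_2)$.

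The image of $\pi_1(\Lambda_q)$ in $\pi_1(M_2)$ contains one meridian of $\Delta'$, namely a loop around a critical value of $\phi$. So it suffices to show that this image is normal.

The space $Y=\{(q,t):q\in T^\circ,\ t\in\Lambda_q\}$ is a fibre bundle over $T^\circ$, because the $m$ punctures vary continuously. Hence the image of $\pi_1(\Lambda_q)$ is normal in $\pi_1(Y)$. Consider the map
$$Y\to M_2,\qquad(q,t)\mapsto(x_1,x_2,v+tu).$$
It is surjective on $\pi_1$, because its restriction to $t=0$ is the projection from a dense Zariski open subset of a vector bundle over $M_2$. Normality follows. ∎

**Proposition 4.5.** *Two meridians of $\Delta$ in $\pi_1(M)$ with disjoint transpositions commute in $\pi_1(\mathcal U)$.*

*Proof.* All meridians of $\Delta$ are conjugate. So it suffices to find one meridian $\sigma$, at one base point, that commutes in $\pi_1(\mathcal U)$ with all meridians disjoint from it. We construct it by letting $x_1$ and $x_2$ collide.

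*Step 1: the limiting pencil.* Fix $x\in C'$ and choose a general $u_0\in V(-4x)$. By Bertini, its divisor is $4x$ plus $n-4$ distinct points of $C'\setminus\{x\}$. Thus $(s_0,s_1,u_0)\in S$.

Next choose a general $v_0\in V(-2x)$. Its divisor is $2x$ plus $n-2$ distinct points of $C'$, none of which is a zero of $u_0$. Consider the sections that vanish on $2x+Z$ for some $Z$ of one of the forms
$$3y,\qquad2y+2y',\qquad2y+p,\qquad2p,\qquad p+p',$$
with $y,y'\in C$ and $p,p'\in D_\infty$. Since $\deg(2x+Z)\le6$, they form a set of codimension at least $2$ in $V(-2x)$. For general $v_0$, the line $v_0+\mathbb Cu_0$ misses this set.

So $\phi_0=-v_0/u_0$ has degree $n-2$, a double pole at $x$, and otherwise simple poles. Its critical points are nondegenerate. It has exactly $m-1$ special values, and none of them is zero.

*Step 2: deformation.* Let $z$ be a coordinate on $C$ centred at $x$, and let $Z_\epsilon$ be the divisor $z^2=\epsilon$. The spaces $V(-Z_\epsilon)$ and $V(-2Z_\epsilon)$ form holomorphic vector bundles over a small $\epsilon$-disc. Extend $v_0$ and $u_0$ to holomorphic sections $v_\epsilon$ and $u_\epsilon$ of these bundles.

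Then $\phi_\epsilon=-v_\epsilon/u_\epsilon$ is a holomorphic family of maps of degree $n-2$. Near $x$,
$$1/\phi_\epsilon=(z^2-\epsilon)\cdot(\text{unit}).$$
The $m-1$ special values of $\phi_0$ move holomorphically and remain distinct. For $\epsilon\ne0$ there is one more special value $t_*(\epsilon)$, coming from the critical point near $x$. It is finite, and it tends to $\infty$ as $\epsilon\to0$. Hence, for small $\epsilon\neq0$,
$$q_\epsilon=(\sqrt\epsilon,-\sqrt\epsilon,v_\epsilon,u_\epsilon)\in T^\circ .$$

By Lemma 4.3, the point $(s_0,s_1,u_0)$ has a good neighbourhood $O$. Choose $t_1>0$ so large that the following hold:

- the special values of $\phi_0$ lie in $|t|<t_1$;
- $(s_0,s_1,u_\epsilon+wv_\epsilon)\in O$ for $|w|\le1/t_1$ and all small $\epsilon$.

In the disc $|t|\le t_1$ minus the special values of $\phi_0$, choose standard generating loops $\gamma_1,\dots,\gamma_{m-1}$ based at $0$, and a path $\alpha$ from $0$ to $t_1$. Take $\epsilon_0>0$ small. For $|\epsilon|\le\epsilon_0$, the $m-1$ bounded special values then stay inside the disc and avoid these paths, while $|t_*(\epsilon)|>t_1$.

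Let $\sigma$ be the loop $\epsilon\mapsto v_\epsilon$, $|\epsilon|=\epsilon_0$. It is a meridian of $\Delta$, and it interchanges the two points of $Z_{\epsilon_0}$. By Lemma 4.4, it suffices to show that $\sigma$ commutes in $\pi_1(\mathcal U)$ with the image of $\pi_1(\Lambda_{q_{\epsilon_0}})$. That group is generated by the $\gamma_i$ and by $\alpha\beta\alpha^{-1}$, where $\beta$ is a simple meridian of $t_*(\epsilon_0)$ in the region $|t|\ge t_1$, based at $t_1$.

*Step 3: the bounded punctures.* The map $(\epsilon,t)\mapsto v_\epsilon+tu_\epsilon$ sends the torus $\{|\epsilon|=\epsilon_0\}\times\gamma_i$ into $M$. So $\sigma$ commutes with $\gamma_i$.

*Step 4: the escaping puncture.* The cylinder $\{|\epsilon|=\epsilon_0\}\times\alpha$ shows that $\sigma=\alpha\sigma'\alpha^{-1}$, where $\sigma'$ is the loop $\epsilon\mapsto v_\epsilon+t_1u_\epsilon$. We must show that $\sigma'$ and $\beta$ commute.

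On the wedge of these two loops, the function $t$ is null-homotopic as a map to $\mathbb C^*$. Since $M$ is invariant under scaling, we may divide by $t$ without changing the free homotopy class of the wedge. Both loops are then given by $u_\epsilon+t^{-1}v_\epsilon$, and they are meridians of $\mathcal D\cap O$ in $O$. The first interchanges the two points of $Z_{\epsilon_0}$, and the second fixes them. Since $O$ is good, they commute in $\pi_1(\mathcal U)$. ∎

### 4.4. Proof of Theorem A

Let $s$ be general, and let $\ell\subset\mathbb C^2$ be the line $p_1=0$. The group $\pi_1(\ell\setminus B)$ maps onto $G$. So every meridian in $G$ is represented by a meridian in $\ell\setminus B$, and $p\mapsto s-p$ carries it to a meridian of $\Delta$ in $M$. Propositions 4.5 and 4.2 now show that *the commutator of two disjoint meridians is central in $G$*.

Next we check that $B$ has a node. Fix $x\ne x'$ in $X$. Take $s_0$ nonzero at both points, and take $s_1$ and $s_2$ general among the sections lying in $\mathfrak m_x\mathfrak m_{x'}^2$ and $\mathfrak m_x^2\mathfrak m_{x'}$ respectively. These ideals have colength $4$, so they are generated by sections in $V$. The resulting map therefore has folds at $x$ and $x'$, whose branch curves are tangent to the two coordinate axes. This configuration persists under small perturbations, so it occurs for a general triple.

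A node gives commuting disjoint meridians, say $\sigma\in\mathcal M_{12}$ and $\tau_0\in\mathcal M_{34}$. Put $J=\{3,\dots,n\}$, so $|J|\ge3$. Since commutators of disjoint meridians are central, $g\mapsto[\sigma,g]$ is a homomorphism from $G[J]$ to the centre $Z(G)$.

The map $\theta$ factors through $G/Z(G)$. This quotient satisfies (C), and it satisfies (T) by Lemma 3.1. By Lemma 2.1(b), every meridian $\tau$ supported in $J$ has the form $\zeta\tau_0^g$, with $\zeta\in Z(G)$ and $g\in G[J]$. Hence
$$[\sigma,\tau]=[\sigma,\tau_0]=1.$$
All meridians are conjugate to $\sigma$, so $G=G^{\rm st}$. Theorem 3.2 and Lemma 2.2 complete the proof. ∎

## 5. The simply connected case

In this section $H$ is abelian and written additively. The group $\tilde B_n(H,\kappa)$ carries the homomorphisms $\theta$ and $\deg$, which send $x_{ij}(a)$ to $(i\,j)$ and to $1$.

**Proposition 5.1.** *Suppose $H$ is generated by $\kappa$ and one further element $\lambda$. Put $\mathcal G=\tilde B_n(H,\kappa)$, $\mathcal G^0=\ker(\theta,\deg)$ and $A=\mathcal G^0\cap\ker\rho$. Then $A=[\mathcal G^0,\mathcal G^0]$ and $\mathcal G^0/A\cong H\otimes\mathcal R_n$. If $\kappa\in2H$, then $A=1$. Otherwise $a\mapsto x_{12}(a)^2x_{12}(0)^{-2}$ induces an isomorphism $H/2H\cong A$.*

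*Proof.* Let $P=\ker\theta$, and let $\mathbf e_i$ be the standard basis of $\mathbb Z^n$. For $g\in P$, write $\rho(g)=(h_1,\dots,h_n)\in H^n$. By Lemma 2.2, conjugates of generators can be computed in $H\wr S_n$. In particular,
$$x_{ij}(a)^g=x_{ij}(a+h_j-h_i),\qquad x_{ij}(0)\,x_{ij}(a)\,x_{ij}(0)^{-1}=x_{ij}(-a).$$
Put $u_{ij}(a)=x_{ij}(a)x_{ij}(0)^{-1}$. It lies in $\mathcal G^0$, and $\rho(u_{ij}(a))=a(\mathbf e_i-\mathbf e_j)$.

*Step 1: a pairing.* Commutators of elements of $P$ lie in the central subgroup $A$. So they are bimultiplicative, depend only on the images under $\rho$, and are unchanged by conjugation. Thus
$$c(a,b)=[u_{ij}(a),u_{jk}(b)]$$
is bimultiplicative and independent of the distinct indices $i,j,k$.

For $g\in P$ and $b=h_j-h_i$, we have $u_{ij}(a)^g=u_{ij}(a+b)u_{ij}(b)^{-1}$. This depends on $g$ only through $b$. Therefore
$$[u_{ij}(a),g]=c(a,h_j-h_i),\qquad u_{ij}(a+b)=c(a,b)\,u_{ij}(a)u_{ij}(b).\tag{3}$$

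Write $x=x_{ij}(0)$. We compute $x_{ij}(a)^2$ in two ways. By (3),
$$x_{ij}(a)^2=u_{ij}(a)u_{ij}(-a)x^2=c(a,a)x^2.$$
On the other hand, $x_{ij}(a)=x^{u_{jk}(a)}$ and $\rho(x^2)=\kappa(\mathbf e_i+\mathbf e_j)$. So (3) also gives $x_{ij}(a)^2=c(a,\kappa)x^2$. Hence
$$c(a,a)=c(a,\kappa)=x_{ij}(a)^2x_{ij}(0)^{-2}.\tag{4}$$

Polarizing the first equality gives $c(a,b)c(b,a)=1$. In particular $c(a,\kappa)^2=c(a,a)^2=1$.

Let $A'$ be the subgroup generated by the values of $c$. Since $H=\langle\kappa,\lambda\rangle$, it is generated by $c(\kappa,\kappa)$ and $c(\lambda,\kappa)$. So $a\mapsto c(a,\kappa)$ is a surjection $H/2H\to A'$. It is trivial if $\kappa\in2H$.

*Step 2: $A=A'$.* Work modulo $A'$, and let $U$ be the subgroup generated by all $u_{ij}(a)$. By (3), $U$ is abelian and each $u_{ij}$ is a homomorphism. Also $U$ is normal, since a conjugate of $u_{ij}(a)$ has the form $x_{kl}(a')x_{kl}(b')^{-1}$.

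Modulo $U$, the generators become elements $t_{ij}=t_{ji}$ independent of $a$. By (R2) and (R3) their squares are central. Being conjugate, these squares all equal one element, of degree $2$. Modulo that element, the $t_{i,i+1}$ generate and satisfy the Coxeter relations of $S_n$. So $(\theta,\deg)$ is injective modulo $U$, and $U=\mathcal G^0/A'$.

Relation (R1) gives $u_{ji}(a)=u_{ij}(-a)$. Put $y=x_{jk}(0)$ and $g=u_{ij}(a)$. Then $g^y=u_{ik}(a)$ and $y^g=x_{jk}(a)$. Using (4), we get
$$u_{ij}(a)^{-1}u_{ik}(a)=[g,y]=x_{jk}(a)^{-1}x_{jk}(0)=u_{jk}(a).$$
So every element of $U$ has the form $\prod_{i<n}u_{in}(a_i)$. Therefore $\rho$ maps $U$ isomorphically onto $H\otimes\mathcal R_n$, and $A=A'$. Since $A'\subset[\mathcal G^0,\mathcal G^0]\subset A$, this group is the commutator subgroup.

*Step 3: the lower bound.* Suppose $\kappa\notin2H$, and let $\chi:H\to\{\pm1\}$ be a character with $\chi(\kappa)=-1$. Take the real Clifford algebra with anticommuting generators $\varepsilon_i$ satisfying $\varepsilon_i^2=1$. Set
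$$x_{ij}(a)\mapsto\frac{1+\chi(a)\varepsilon_i\varepsilon_j}{\sqrt2}.$$
Relations (R1) and (R2) clearly hold. Relation (R3) holds because conjugation by the image of $x_{jk}(b)$ fixes $\varepsilon_i$ and sends $\varepsilon_j$ to $\chi(b)\varepsilon_k$.

The element $x_{ij}(a)^2$ maps to $\chi(a)\varepsilon_i\varepsilon_j$. By (4), $c(a,\kappa)$ maps to $\chi(a)$. The characters with $\chi(\kappa)=-1$ generate the dual of $H/2H$. So $H/2H\to A$ is injective. ∎

**Proof of Theorem C.** Apply Proposition 5.1 to $H=\Pi=\mathbb Z^2/\Lambda$. To identify $r$, we count the characters $\chi:\Pi\to\{\pm1\}$ with $\chi(\kappa)=-1$. By (1), one with $\chi(\lambda)=-1$ exists exactly when $K$ is even. One with $\chi(\lambda)=1$ exists exactly when $K+L$ is even. So there are $r$ of them.

If $\kappa\in2\Pi$, there are none. Otherwise there are $|\Pi/2\Pi|/2$, which equals $\dim_{\mathbb F_2}\Pi/2\Pi$ because this dimension is $1$ or $2$. In both cases $A\cong(\mathbb Z/2)^r$.

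Finally, $P=\ker\theta$ is finitely generated, and $[P,P]\subset A$ is finite and central. So $P$ is nilpotent of class at most $2$, and its centre has finite index. ∎

**Remark 5.2.** Let $\tilde B_n^{(2)}$ be the group of pairs in $\tilde B_n\times\tilde B_n$ with the same permutation and the same degree. The two projections $\mathbb Z^2\to\mathbb Z$ induce a map $\tilde B_n(\mathbb Z^2,(1,1))\to\tilde B_n^{(2)}$. By Proposition 5.1 it induces isomorphisms on $A$, on $\mathcal G^0/A$ and on $\mathcal G/\mathcal G^0$, so it is an isomorphism.

For simply connected $X$, the pair $(\Pi,\kappa)$ is a quotient of $(\mathbb Z^2,(1,1))$. Hence the group $G$ of Theorem A is a quotient of $\tilde B_n^{(2)}$, with meridians coming from pairs of half-twists. This is property $(*)$ of [ADKY, §3], whose general validity was asked about there.

**Proof of Corollary D.** (1) The group $\Pi$ is a central extension of $\pi_1(X)$, and $G$ is a central extension of a subgroup of $\Pi\wr S_n$. This gives one implication. Conversely, the stabilizer of a sheet, in $G$ or in $\bar G$, maps onto $\pi_1(X)$.

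(2) These data determine $n$ and the pair $(\Pi,\kappa)$.

(3) Let $Q\subset P$ be the subgroup generated by the squares of all meridians. It is standard that $\pi_1(X_{\rm gal})=P/Q\langle\delta\rangle$; see [Li].

We have $P=\mathcal G^0Q$, and $A\subset Q$ by (4). The element $x_{ik}(0)^2x_{jk}(0)^{-2}\in Q\cap\mathcal G^0$ has image $\kappa(\mathbf e_i-\mathbf e_j)$ under $\rho$. So $P/Q$ is a quotient of $(\Pi/\kappa)\otimes\mathcal R_n$. Reducing $\rho$ modulo $\kappa$ kills $Q$ and provides an inverse. Since $\Pi/\kappa=\mathbb Z/m$, generated by $\lambda$, we get
$$P/Q\cong(\mathbb Z/m)\otimes\mathcal R_n\cong(\mathbb Z/m)^{n-1}.$$
By Lemma 3.1 the first entry of $\rho(\delta)$ is $-\lambda$. Since $\delta$ is central, $\rho(\delta)=(-\lambda,\dots,-\lambda)$. This element has order $m$ in $P/Q$, so the quotient by it is $(\mathbb Z/m)^{n-2}$. ∎
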